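# The Casimir force between macroscopic gaps in a two dimensional dimer system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the scaling limit of the correlation of finitely many neutral gaps in the dimer system on the square lattice, when the gaps are as large as the distances between them. The gaps may have any shape and any microscopic structure, provided they force no dimers and the height and winding stay bounded along their boundaries. The limit is a determinant that depends only on the shapes, times a theta series in which each gap enters through one harmonic function. We deduce the Casimir law for parallel plates. For two of Ciucu's fluctuating slits, of length $L$ and at distance $d\ll L$, the logarithm of the limit is asymptotic to $\pi L/(24d)$ or to $-\pi L/(12d)$, according to a parity. This disproves his conjecture on the Casimir force and gives the law that replaces it.

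## 1. Introduction

Color the vertices of $\mathbb Z^2\subset\mathbb C$ in chessboard fashion, with the origin black. A *gap* is a finite set $O$ of closed unit faces whose union is connected and has connected complement. Discard these faces and glue the others along their common edges. A vertex that loses all four faces disappears, and is called a *monomer*. A vertex that loses exactly two opposite faces splits in two, and is called a *separation*. In the resulting planar graph $\mathbb Z^2(O)$ the gap is a single face, bounded by a simple cycle $\partial O$.

The gap is *neutral* if the number of monomers minus the number of separations is the same for both colors. The *correlation* of neutral gaps is
$$\omega(O_1,\dots,O_m)=\lim_{N\to\infty}\frac{\operatorname M(AD_N(O_1,\dots,O_m))}{\operatorname M(AD_N)},\tag{1.1}$$
where $\operatorname M$ counts perfect matchings and the gaps are made at the center of the Aztec diamond $AD_N$.

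Ciucu [9] proposed that small charged gaps obey Coulomb's law, and Dubédat [11] proved this for monomers. That law is silent about neutral gaps. In [10] Ciucu computed the interaction of long collinear strings of alternating monomers and separations, which he called fluctuating slits. He conjectured that two parallel slits of length $L$ at distance $d$ have normalized correlation $\sqrt{1+L^2/d^2}$ in the scaling limit, and viewed this as an analog of the Casimir force [10, Conjecture 5.2].

In this paper we find the interaction of any number of macroscopic neutral gaps of general shape. A Casimir force is indeed present. Its effect on the correlation is exponential in $L/d$, and in the configuration of the conjecture it is repulsive.

Laws of this kind are predicted by conformal field theory; see [1], [3] for strips, [2] for two bodies of arbitrary shape, and [19] for collinear slits. On the rigorous side, Kenyon [14] found the asymptotic number of tilings of Temperleyan polygons, and discrete Gaussian laws for the heights of holes appear in [4], [6], [18]. These results, like the convergence theorems for the coupling function in [13], [20], [21], use boundaries with a special structure. As Chelkak and Deiman point out [6], even regions made of $2\times2$ blocks have been out of reach. Our arguments need no exactly solvable boundary condition.

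Section 2 states the general law. Section 3 expresses the correlation as a scattering determinant. Section 4 contains estimates valid near a general boundary, and Section 5 uses them to treat one gap. Section 6 evaluates the limit of the determinant. Sections 7 and 8 deal with parallel plates and with fluctuating slits.

## 2. The interaction of macroscopic neutral gaps

Call a neutral gap *proper* if $\omega(O)>0$ and every nonempty finite set of like-colored vertices of $\mathbb Z^2(O)$ has more neighbors than elements. The latter condition says that no finite part of the graph is forced to be matched within itself. A sequence $(O_n)$ of proper gaps is *flat* if the sums
$$\sum_{v\in J,\ v\text{ white}}(3-\deg v),\qquad \sum_{v\in J,\ v\text{ black}}(3-\deg v)\tag{2.1}$$
are bounded, uniformly in $n$ and in the arc $J$ of $\partial O_n$.

**Remark 1.** Up to normalization and bounded error, the sum of the two quantities in (2.1) is the winding of $J$, and their difference is the change of the height function along $J$. Deleting a simply connected union of $2\times2$ blocks with bounded winding gives flat gaps, so every smooth shape occurs as a limit. Fluctuating slits are also flat.

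A *body* is a compact connected set $X\subset\mathbb C$, not a point, with connected complement. Let $\varphi$ map $\widehat{\mathbb C}\setminus X$ conformally onto $\{|\zeta|>1\}$, with $\varphi(\infty)=\infty$ and $\varphi'(\infty)>0$. The conformal radius is $\rho=(|\varphi|^2-1)/|\varphi'|$. Denote the four sublattices by
$$B_0=2\mathbb Z^2,\qquad B_1=B_0+1+i,\qquad W_0=B_0+1,\qquad W_1=B_0+i.$$

The first result identifies what remains of a gap in the scaling limit.

**Theorem 2.1.** *Let $(O_n)$ be flat, and let $O_n/n$ tend to a body $X$ in the Hausdorff metric. Then there are a subsequence and a bounded real harmonic function $u$ on $\widehat{\mathbb C}\setminus X$ with the following property. If $w$ is white and $w/n\to z\notin X$, the probability that the edge $wb$ is a dimer in the presence of $O_n$ is*
$$\frac14+\frac1{\pi n}\operatorname{Re}\left[(b-w)\left(2\pi i\,\partial_z u(z)\mp\frac{e^{2\pi iu(z)}}{\rho(z)}\right)\right]+o\left(\frac1n\right),\tag{2.2}$$
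*with the upper sign for $w\in W_0$ and the lower sign for $w\in W_1$.*

When (2.2) holds we say that $O_n$ *converges to* $(X,u)$. This determines $u$ up to an additive integer. Subsequences cannot be avoided, as translating a gap by $1+i$ changes $u$ by $\frac12$.

Consider now pairs $(X_j,u_j)$, $j=1,\dots,m$, with disjoint bodies. Let $\mathcal H$ be the Hilbert space of real functions on the plane, modulo constants, with norm $\|v\|^2=\int|\nabla v|^2$. Let $\mathcal H_j$ consist of the functions harmonic off $X_j$, and let $P_j$ be the orthogonal projection onto it. Define the *Gram operator*
$$\mathcal G=(P_iP_j)_{i,j=1}^m\quad\text{on }\mathcal H_1\oplus\dots\oplus\mathcal H_m .$$
Its off-diagonal blocks are smoothing, hence of trace class. It is injective, because elements of different $\mathcal H_j$ have Laplacians with disjoint supports. Thus $\det\mathcal G>0$.

For $k\in\mathbb Z^{m-1}$ set $k_m=0$. Let $h_k$ be the bounded harmonic function outside the bodies such that $h_k-u_j-k_j\to0$ at $X_j$. (It is $\sum u_j$ plus the solution of a Dirichlet problem with continuous data.) Define
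$$\mathcal E(k)=\sum_{j=1}^m\oint_{\Gamma_j}\big((u_j+k_j)\,\partial_\nu h_k-h_k\,\partial_\nu u_j\big)\,|dz|,\tag{2.3}$$
where $\Gamma_j$ is any smooth Jordan curve surrounding $X_j$ alone, and the normal $\nu$ points towards $X_j$. For smooth data, Green's formula shows that $\mathcal E(k)$ is the Dirichlet energy of $h_k$ minus the sum of the energies of the $u_j$. It is a quadratic polynomial in $k$, and the matrix of its quadratic part is the capacitance matrix $\operatorname{Cap}$ of the bodies.

**Theorem 2.2 (The Casimir law).** *Let the flat sequences $(O_{j,n})_n$ converge to $(X_j,u_j)$, $j=1,\dots,m$, where the bodies are disjoint. Then*
$$\lim_{n\to\infty}\frac{\omega(O_{1,n},\dots,O_{m,n})}{\omega(O_{1,n})\cdots\omega(O_{m,n})}
=\left(\frac{\det(\frac12\operatorname{Cap})}{\det\mathcal G}\right)^{1/2}\sum_{k\in\mathbb Z^{m-1}}e^{-\frac\pi2\mathcal E(k)}.\tag{2.4}$$

**Remark 2.** The first factor in (2.4) depends only on the bodies. The whole microscopic structure of a gap enters through $u_j$, which is read off from (2.2) with the other gaps absent. One may think of $u_j$ as the mean height around the $j$th gap, and of $k$ as the relative heights of the gaps.

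## 3. Waves scattered by a gap

For an edge with white end $w$ and black end $b$, set $K(w,b)=b-w$. We use the same weights on $\mathbb Z^2(O)$, and denote the resulting matrix by $K_O$.

**Lemma 3.1.** *If $O$ is neutral, both sums (2.1) equal $-2$ for $J=\partial O$, and $K_O$ is a Kasteleyn matrix.*

*Proof.* The two sums add up to $-4$, the total turning of $\partial O$. Each discarded face has two corners of each color. A monomer accounts for four such corners, and a vertex $v\in\partial O$ for $5-\deg v$, with an overcount of four at each separation. Since $O$ is neutral and $\partial O$ is alternating, the two sums are equal. If $\partial O$ has length $2l$, the alternating product of weights around it is therefore $\prod_w i^{\deg w-1}=(-1)^{l+1}$. This is Kasteleyn's condition, and it also holds at the square faces. $\square$

Throughout, functions $F$ on black vertices are real on $B_0$ and imaginary on $B_1$. Functions $G$ on white vertices are real on $W_0$ and imaginary on $W_1$. Using $1$ or $i$ as a basis at each vertex makes $K$ a real matrix.

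We call $F$ *holomorphic* where $K_OF=0$, and $G$ holomorphic where $GK_O=0$. The equations at the vertices of $\partial O$ are included. For a square face $f$, let $F(f)$ be the sum of the values at its two black corners, and define $G(f)$ likewise. We write $F_n\to F$ if $F_n(f)-F(f/n)\to0$ locally uniformly. Every statement about black functions has a white counterpart.

We use the following standard facts (see [13]). Away from the gaps, a holomorphic function is discrete harmonic on each sublattice. So a locally bounded sequence has a subsequence converging to a holomorphic function. The coupling function $K^{-1}$ is the inverse of $K$ that decays at infinity. If $\sigma=1$ for $w\in W_0$ and $\sigma=i$ for $w\in W_1$, then $K^{-1}(\cdot,w)\sigma$ has face values
$$\frac{\sigma}{\pi(f-w)}+O(|f-w|^{-2}).\tag{3.1}$$
Finally, the entries of the inverse Kasteleyn matrix at the center of $AD_N$ converge to those of $K^{-1}$ [8, §5].

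By neutrality, after adding finitely many isolated edges to one of the graphs $\mathbb Z^2$ and $\mathbb Z^2(O)$, we can identify their vertex sets, preserving colors and moving only vertices at the gap. Then $K_O=K+V$, with $V$ supported next to $O$. By Lemma 3.1, $\omega(O)=|\det(1+VK^{-1})|$. For proper $O$ we may thus set $T=(1+VK^{-1})^{-1}V$, and $K_O$ has the two-sided inverse
$$K_O^{-1}=K^{-1}-K^{-1}TK^{-1}.\tag{3.2}$$

An *outgoing wave* is a function $K^{-1}\sigma$ with $\sigma$ supported next to $O$. If $KI=0$ in a region of $\mathbb Z^2$ containing $O$, define the *scattered wave* $SI=-K^{-1}TI$. It is outgoing, and $K_O(I+SI)=0$ in that region.

For several gaps, (1.1) equals $|\det(1+\sum_jV_jK^{-1})|$. Dividing the $j$th block row by $1+V_jK^{-1}$ gives
$$\frac{\omega(O_1,\dots,O_m)}{\omega(O_1)\cdots\omega(O_m)}=|\det(1-\mathcal S)|,\qquad(\mathcal SR)_i=S_i\sum_{j\ne i}R_j,\tag{3.3}$$
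where $\mathcal S$ acts on $m$-tuples of outgoing waves. This is a dimer version of the scattering formula for Casimir energies in [12].

Suppose $O_n/n\to X$. Let $\chi$ be smooth, compactly supported and equal to $1$ near $X$, and put $\chi_n=\chi(\cdot/n)$. An outgoing wave $R$ decays at infinity, so
$$(1-\chi_n)R=K^{-1}\sigma,\qquad\sigma=K\big((1-\chi_n)R\big).\tag{3.4}$$
The source $\sigma$ is supported where $\chi_n$ varies, and has size $O(|R|/n)$ there. By (3.1), a limit of outgoing waves therefore vanishes at $\infty$.

## 4. The argument of a discrete holomorphic function

In this section $O$ belongs to a flat sequence. The main point is that a count of signs bounds the argument of a holomorphic function, whatever the structure of $\partial O$. Related counts underlie the embedding theorems in [15].

If $F$ and $G$ are holomorphic inside a contour surrounding $O$, the real flow $G(w)K(w,b)F(b)$ has no divergence. As in [7], it has a *primitive* $H$ on faces, which increases by this amount when $wb$ is crossed with $w$ on the left. We normalize $H(O)=0$. Adding two consecutive increments shows that if $F_n\to F$ and $G_n\to G$, then the increments of $H_n/n$ converge to those of $\frac12\operatorname{Im}\int FG\,dz$.

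**Lemma 4.1.** *Let $F$ and $G$ be holomorphic on a finite set of vertices.*

(a) *There are positive multipliers of the edge weights, arbitrarily close to $1$, and nowhere vanishing functions, arbitrarily close to $F$ and $G$, that satisfy the modified equations on this set.*

(b) *Inside a contour, and in particular at $O$, the values of $H$ lie between its extreme values along the contour.*

*Proof.* (a). By (3.2) the rows in question are independent, so their kernel varies continuously with the weights. Fix a black vertex $b$. By properness and Hall's theorem, the white vertices of the set can be matched to black vertices other than $b$. So for generic weights the rows remain independent when column $b$ is deleted, and the kernel contains a vector not vanishing at $b$. A generic vector of the kernel then vanishes nowhere. The same holds for columns.

(b). By (a) we may assume that $F$ and $G$ vanish nowhere. Around a face of length $2l$, the outward increments of $H$ are the products $GKF$ taken with alternating signs. By Lemma 3.1 their alternating product has sign $(-1)^l(-1)^{l+1}=-1$. So both signs occur, and $H$ has no local extremum. $\square$

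An *argument* of $F$ is an integer valued function $\theta$ on black vertices such that
$$F(b)\in i^{\theta(b)}[0,\infty),$$
and such that $|\theta(b)-\theta(b')|=1$ whenever $b,b'$ are opposite corners of a square face, or consecutive neighbors of a white vertex of degree four.

**Lemma 4.2 (Counting signs).** *Let $\gamma$ be a simple cycle of face diagonals through black vertices, surrounding $\partial O$, and let $F$ be holomorphic inside $\gamma$. Suppose that the values $F(f)$ along $\gamma$ are nonzero, that consecutive ones have ratio within $\frac12$ of $1$, and that the continuous branch of $\arg F(f)$ along $\gamma$ is single valued, with oscillation at most $\Theta_0$. Then $F$ has an argument inside $\gamma$ whose oscillation is bounded in terms of $\Theta_0$ and the bound on (2.1).*

*Proof.* Take signs from a close approximation $F'$ given by Lemma 4.1(a). For a diagonal $b\to b'$ of a square face, define $\delta=\pm1$ by $F'(b')/F'(b)\in i^\delta(0,\infty)$.

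Go counterclockwise through the square faces at a white vertex $w$. Two consecutive terms $(b-w)F'(b)$ have opposite signs precisely when $\delta=1$. The equation at $w$ forces at least one change of sign. Hence $e(w)=\sum\delta$ is $0$ or $4$ if $w\notin\partial O$, while
$$e(w)=\sum\delta-(3-\deg w)\ge0\qquad\text{if }w\in\partial O .$$
Sum over all $w$ inside $\gamma$. Interior diagonals cancel in pairs, and the diagonals of $\gamma$ contribute zero by hypothesis. Lemma 3.1 gives
$$\sum_we(w)=2.\tag{4.1}$$

Thus $e(w)=0$ off $\partial O$, and $\delta$ is the increment of a single valued function $\theta$. At a white vertex of degree four on $\partial O$, the three increments add up to $e(w)-1=\pm1$. So $\theta$ is an argument of $F'$, hence of $F$. Its oscillation is bounded on $\gamma$ by hypothesis, and on $\partial O$ by (4.1) and flatness.

Let $Y$ be the union of the two intervals spanned by these boundary values, each enlarged by one unit at both ends. Suppose $t\notin Y$ and $\theta(b)=t$. Then neither $b$ nor its diagonal neighbors lie on the boundary, so $F$ is discrete harmonic at $b$. Moreover $i^{-t}F$ is nonnegative on $\{\theta=t\}$. It is nonpositive at the adjacent points of the same sublattice, where $\theta=t\pm2$. By the maximum principle, $F=0$ on $\{\theta=t\}$.

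Choose $p:\mathbb Z\to\mathbb Z$ with steps $\pm1$ and range of bounded length, acting on each interval of $Y$ as a translation by a multiple of $4$; elsewhere let it zigzag. Then $p\circ\theta$ is the required argument. $\square$

The next proof applies the length–area method to the square tilings of Brooks, Smith, Stone and Tutte [5].

**Lemma 4.3 (Harnack inequality).** *For every $\Theta$ there is $\kappa$ with the following property. If $r\ge1$ and $F$ is holomorphic in a gap-free box of radius $\kappa r$, with an argument of oscillation at most $\Theta$, then $|F(f)|\le2|F(f')|$ for all faces in the concentric box of radius $r$.*

*Proof.* Extend $F$ linearly along dual edges. On the boundary of the dual square around a white vertex $w$, the equation $KF=0$ says that $F$ has the form $z\mapsto az+b$. The image is a positively oriented square $\Sigma_w$, possibly a point. The dual square around a black vertex is mapped into a line.

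The value at a face with black corners $b,b'$ lies between the rays of angles $\frac\pi2\theta(b)$ and $\frac\pi2\theta(b')$. This selects a bounded branch $\vartheta$ of $\arg F$ on dual edges, away from the zeros of $F$. The image of each dual square lies in a closed half-plane on which this branch is single valued, since $\theta$ varies by at most $2$ among the vertices involved.

For $0<s<s'$, let $\tau(z)$ be $|z|$ truncated to $[s,s']$. Stokes' formula gives, for every box $Q$ of dual squares,
$$\sum_{w\in Q}\int_{\Sigma_w\cap\{s<|z|<s'\}}\frac{dx\,dy}{|z|}=-\oint_{\partial Q}\vartheta\,d(\tau\circ F).\tag{4.2}$$

Suppose the conclusion fails, and scale so that $|F(f')|\le1$ and $|F(f)|\ge2$. Let $Q_j$ be the concentric box of radius $j>r+1$. The values of $|F|$ on $\partial Q_j$ cover $(1,2)$. Otherwise the right side of (4.2) would vanish for some subinterval, whereas the left side is positive, because a dual path from $f'$ to $f$ is mapped to sides of squares $\Sigma_w$.

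Now take $[s,s']=[1,2]$, and let $o_w$ be the oscillation of $\tau$ on $\Sigma_w$. This square has diameter at least $o_w$, and contains the center of a disc of radius $o_w/2$ lying in the annulus. So its term in (4.2) is at least $c\,o_w^2$. The variation of $\tau$ along a side of $\Sigma_w$ is at most $2o_w$.

Put $A_j=1+\sum_{w\in Q_j}o_w^2$, and let $L_j$ be the sum of $o_w$ over the white squares adjacent to $\partial Q_j$. We have shown that $L_j\ge c$. Hence (4.2) and the Cauchy–Schwarz inequality give
$$A_j\le CL_j\le C'j,\qquad L_j^2\le Cj\,(A_{j+1}-A_{j-1}).$$
These imply $1/A_{j-1}-1/A_{j+1}\ge c'/j$. Summing over $r+2<j<\kappa r-1$ gives a contradiction if $\kappa$ is large. $\square$

**Lemma 4.4 (Reaching the gap).** *Given $\Theta$, for every sufficiently large $L$ there is $C$ with the following property. Let $f$ be at distance between $L/2$ and $L$ from $O$. Let $F$ and $G$ be holomorphic within distance $3L$ of $f$, with arguments of oscillation at most $\Theta$. Then $|H(f)|\le C|F(f)G(f)|$.*

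*Proof.* Fix a corner of $f$, and call the vertices at lattice distance $r$ from it *layer* $r$. Let $D_r$ be the Aztec diamond formed by the faces having a corner in a layer at most $r$. Fix an integer $r_0>\Theta$. For large $L$, Lemma 4.3 gives $|F|\le2|F(f)|$ at the black vertices of $D_{r_0}$.

Let $r>r_0$. Suppose that $D_r$ contains no face of $O$, and that $|F|\le\mu$ on $D_{r-1}$. The new vertices of $D_r$ are the four corners of layer $r+1$ and the non-corner vertices of layer $r+2$. If the former are black, the equations at the corners of layer $r$ bound $F$ there by $3\mu$.

If the latter are black, consider the $r+1$ of them on the northeast side; the other sides are alike. Consecutive ones are $w+1$ and $w+i$, where $w$ has degree four and its other two neighbors are in $D_{r-1}$. Therefore
$$|F(w+i)-iF(w+1)|\le2\mu .$$
If $|F|>2r\mu$ somewhere on this side, then each ratio $F(w+i)/F(w+1)$ is a positive multiple of $i$. So $\theta$ increases by $r>\Theta$ along the side, which is impossible. Thus $|F|\le3r\mu$ on $D_r$.

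The same holds for $G$. The largest $D_r$ containing no face of $O$ has $r\le2L$ and shares an edge with $O$. Summing the increments of $H$ along a dual path through $D_r$ into $O$ proves the lemma. $\square$

## 5. A single gap in the scaling limit

Let $(O_n)$ and $X$ be as in Theorem 2.1. The letters $\Gamma,\Gamma'$ denote level curves of $|\varphi|$. Given $g$ holomorphic on $\widehat{\mathbb C}\setminus X$, consider the following boundary condition for functions holomorphic between $X$ and some $\Gamma$:
$$F=e^g\sqrt{\varphi'}\,\sum_{r\in\mathbb Z}a_r\varphi^r,\qquad a_{-1-r}=\overline{a_r}.\tag{5.1}$$
Equivalently, the series $\sum a_r\zeta^r$ extends across $|\zeta|=1$, and its product with $\zeta^{1/2}$ is real there.

If $I$ is holomorphic near $X$, there is exactly one function $SI$, holomorphic off $X$ and vanishing at $\infty$, such that $I+SI$ satisfies (5.1). Indeed, the coefficients $a_r$ with $r\ge0$ must be those of $I$.

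**Proposition 5.1.** *There are a subsequence and a function $g$ with bounded imaginary part such that the following holds. If $KI_n=0$ and $I_n\to I$ in a neighborhood of $X$, then $S_nI_n\to SI$ off $X$.*

The boundary condition comes from the following lemma.

**Lemma 5.2.** *Let $F_n$ and $G_n$ be holomorphic inside $n\Gamma$, with arguments of bounded oscillation, and let them converge between $X$ and $\Gamma$ to functions $F$ and $G$ without zeros. Then, in the coordinate $\zeta=\varphi(z)$, the form $FG\,dz$ extends holomorphically across the unit circle and is real along it.*

*Proof.* Fix $\Gamma'$ inside $\Gamma$. The oscillation of $H_n$ along $n\Gamma'$ is $O(n)$. By Lemma 4.1(b), a subsequence of $H_n/n$ converges between $X$ and $\Gamma'$ to a bounded harmonic function $H$, with $dH=\frac12\operatorname{Im}(FG\,dz)$.

Let $\rho_n$ be the conformal radius of the exterior of $O_n$. It satisfies $\Delta\log\rho_n=-4/\rho_n^2$. By Koebe's theorem it is comparable, inside $n\Gamma'$, to the distance from $O_n$. Set $\lambda(f)=\rho_n(f)|F_n(f)G_n(f)|$. On a fixed neighborhood of $\Gamma'$ we have $\lambda\ge2cn$ for some $c>0$. We claim that inside $n\Gamma'$,
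$$|H_n(f)|\le C\lambda(f)\qquad\text{if }0<\lambda(f)\le cn\text{ and }\operatorname{dist}(f,O_n)\ge L,\tag{5.2}$$
with $C$ and $L$ independent of $n$.

Consider the circle of radius $\varepsilon\operatorname{dist}(f,O_n)$ about $f$, with $\varepsilon$ fixed and so small that Lemma 4.3 applies to twice this disc. The mean of $\log\rho_n$ on the circle is below its central value by at least some $c_0(\varepsilon)>0$. By Lemma 4.3 and compactness, once $L$ is large, $F_n/F_n(f)$ and $G_n/G_n(f)$ are as close as we wish on the disc to holomorphic functions of modulus at least $\frac12$. So the mean of $\log|F_nG_n|$ is as close as we wish to its central value. Hence some face $f'$ on the circle satisfies
$$\lambda(f')\le e^{-c_0/2}\lambda(f),\qquad|H_n(f')-H_n(f)|\le C\lambda(f).$$

Repeat this step. As $\lambda$ decreases, we never reach $n\Gamma'$ and never revisit a face. We therefore arrive at a face at distance between $L/2$ and $L$ from $O_n$. Summing the geometric series and applying Lemma 4.4 proves (5.2).

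In the limit, $|H|\le C\rho|\nabla H|$ wherever $\rho|\nabla H|$ is small enough. In the coordinate $\zeta$ this quantity is $(|\zeta|^2-1)|\nabla_\zeta H|$. Since $H$ is bounded, Fatou's theorem shows that it tends to $0$ along almost every radius. So $H$ has boundary values $0$ almost everywhere. Being bounded, it extends continuously by $0$, and the reflection principle completes the proof. $\square$

*Proof of Proposition 5.1.* We pass to subsequences freely.

*Constant incoming waves.* For $a\in\mathbb C\setminus\{0\}$ let $F_n^a=a+S_na$, where $a$ also denotes the function with constant face value $a$. By Lemma 4.2, applied to arbitrarily large contours, $F^a_n$ has arguments of uniformly bounded oscillation.

Let $\mu_n$ be the supremum of $|S_na|$ outside $n\Gamma$. By the maximum principle it is comparable to the maximum along $n\Gamma$. By Lemma 4.3 and (3.4), $F_n^a/(1+\mu_n)$ converges off $X$ to a nonzero function holomorphic on $\widehat{\mathbb C}\setminus X$. This limit has no finite zeros and has a bounded single valued argument, so it cannot vanish at $\infty$. Hence $\mu_n$ is bounded.

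Thus $F_n^a\to F^a$, where $F^a$ is real linear in $a$, has no zeros, has bounded argument, and equals $a$ at $\infty$. Define white limits $G^c$ in the same way.

Write $F^aG^c\,dz=Q_{a,c}(\zeta)\,d\zeta$. By Lemma 5.2 and reflection, $i\zeta Q_{a,c}$ is rational and real on the unit circle, and its only poles are simple ones at $0$ and $\infty$. So it has exactly two zeros, both on the circle.

The ratios $\Phi=F^i/F^1$ and $\Psi=G^i/G^1$ are therefore rational in $\zeta$, real on the circle, and equal to $i$ at $\infty$. For generic real $s,s'$, the function
$$Q_{i-s,\,i-s'}=(\Phi-s)(\Psi-s')\,Q_{1,1}$$
has at least $\deg\Phi+\deg\Psi$ zeros. So both degrees are $1$, and
$$\Phi=i\,\frac{\zeta-\eta}{\zeta+\eta},\qquad\Psi=i\,\frac{\zeta-\tilde\eta}{\zeta+\tilde\eta},\qquad|\eta|=|\tilde\eta|=1 .$$
Since $\Phi\Psi Q_{1,1}=Q_{i,i}$ is regular on the circle, the zeros of $Q_{1,1}$ are $-\eta$ and $-\tilde\eta$.

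Set $E=F^1/(1+\eta/\varphi)$ and $\tilde E=G^1/(1+\tilde\eta/\varphi)$. Both have bounded argument. Their product is a constant multiple of $\varphi'$, so $\varphi'$ has bounded argument too. We have the first equality below, and define $g$ by the second:
$$F^a=E\cdot(a+\eta\bar a/\varphi),\qquad e^{2g}=\eta E^2/\varphi'.\tag{5.3}$$
Then $\operatorname{Im}g$ is bounded, and each $F^a$ satisfies (5.1).

*General solutions.* Let $F_n$ be holomorphic inside and near $n\Gamma'$, and let $F_n\to F$ near $\Gamma'$. For a large real constant $t$, Lemma 4.2 applies to $F_n+tF_n^1$. By Lemma 4.3, $F_n$ then converges everywhere between $X$ and $\Gamma'$.

By Lemma 5.2, $FG^1dz$ and $FG^idz$ extend across the circle and are real on it. So $F/F^1$ is meromorphic and real on the circle, and its products with $Q_{1,1}$ and $\Psi Q_{1,1}$ are regular. Its only possible pole is thus a simple one at $-\eta$. This says that $F$ satisfies (5.1).

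*General incoming waves.* Take $\Gamma$ inside $\Gamma'$, both in the region where $I_n$ converges, and let $\mu_n$ be the supremum of $|S_nI_n|$ outside $n\Gamma$. A subsequence of $(I_n+S_nI_n)/(1+\mu_n)$ converges near $\Gamma'$. By the previous step it converges inside $\Gamma'$ too, and the limit satisfies (5.1).

If $\mu_n\to\infty$, this limit is nonzero, is holomorphic off $X$, and vanishes at $\infty$, contradicting (5.1). So $\mu_n$ is bounded, and every subsequential limit of $S_nI_n$ equals $SI$. $\square$

*Proof of Theorem 2.1.* Put $u=\operatorname{Im}g/\pi$, so that $g'=2\pi i\,\partial_zu$. For $I(z')=\sigma/(z'-z)$, summing the series (5.1) gives
$$(I+SI)(z')=e^{g(z')}\sqrt{\varphi'(z')}\left(\frac c{\varphi(z')-\varphi(z)}-\frac{\bar c}{\varphi(z')\overline{\varphi(z)}-1}\right),\qquad c=\sigma e^{-g(z)}\sqrt{\varphi'(z)} .$$
Hence $SI(z)=\sigma g'(z)-\bar\sigma e^{2\pi iu(z)}/\rho(z)$. The probability of the edge $wb$ is $K(w,b)K_{O_n}^{-1}(b,w)$. Now (2.2) follows from (3.1), (3.2) and Proposition 5.1, with $\sigma=1$ or $\sigma=i$. $\square$

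Condition (5.1) depends only on $u$ modulo $1$. So if $O_n$ converges to $(X,u)$, then Proposition 5.1 holds along the whole sequence.

## 6. From the scattering determinant to a Coulomb gas

Assume the hypotheses of Theorem 2.2. Choose cutoffs $\chi_j$ as in (3.4), with disjoint supports. Choose disjoint closed annuli $\Omega_j$, avoiding the bodies, that contain the supports of the $\nabla\chi_j$. For $z\in\Omega_i$ and $z'\in\Omega_j$ with $i\ne j$, define the real linear map of $\mathbb C$
$$\mathcal A(z,z')\sigma=-\bar\partial\chi_i(z)\;S_i\!\left[\frac\sigma{\pi(\,\cdot-z')}\right]\!(z),$$
and put $\mathcal A=0$ for $i=j$. Let $\mathcal D=\det(1-\mathcal A)$ be the Fredholm determinant of this continuous $2\times2$ kernel.

**Lemma 6.1.** *The determinant in (3.3) converges to $\mathcal D$.*

*Proof.* By (3.4), $\mathcal S$ is the composition of two maps: replace each wave $R_j$ by its source $\sigma_j$, and then form $S_i\sum_{j\ne i}K^{-1}\sigma_j$. Composing them in the other order does not change the determinant.

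Combine the values of a source at the two white vertices of each $2\times2$ cell into one complex number. For a convergent wave $R$, Taylor's formula shows that this number is $-\frac4n(\bar\partial\chi\cdot R+o(1))$. By (3.1) and Proposition 5.1, the matrix acting on sources has entries $\frac4{n^2}(\mathcal A(z,z')+o(1))$, uniformly. As $4/n^2$ is the scaled area of a cell, each term of the Fredholm expansion is a convergent Riemann sum. Hadamard's inequality gives dominated convergence. $\square$

**Lemma 6.2.** *Replace each $X_j$ by $X_j^t=X_j\cup\{|\varphi_j|\le t\}$, keeping $u_j$. Then $\mathcal D$ and the right side of (2.4) are both continuous as $t\downarrow1$.*

*Proof.* The condition (5.1) becomes $a_{-1-r}=t^{2r+1}\overline{a_r}$, so the kernel $\mathcal A$ converges uniformly. The functions $h_k$ converge by the maximum principle, and hence so do the coefficients of the polynomial (2.3). The projections $P_j^t$ decrease strongly to $P_j$. For $i\ne j$ and $t<t_0$, the operators $P_i^tP_j^t=P_i^t(P_i^{t_0}P_j^{t_0})P_j^t$ therefore converge in trace norm. $\square$

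We may thus assume that each $\partial X_j$ is an analytic Jordan curve across which $u_j$ is harmonic. Let $\psi_j$ map the unit disc conformally onto the interior of $X_j$. Let $\gamma_j=\sum_r\gamma_{jr}x^r$ be holomorphic in the closed disc, with $\operatorname{Im}\gamma_j=\pi u_j\circ\psi_j$ on the circle.

On the disjoint union of $m$ discs, define a symmetric function $\mathcal L$ by
$$\mathcal L_{jj}(x,y)=\log\frac{\psi_j(x)-\psi_j(y)}{x-y},\qquad \mathcal L_{ij}(x,y)=\log(\psi_i(x)-\psi_j(y))\quad(i<j).$$
Let $\mathcal L_{ir,js}$ be its Taylor coefficients. For $q\in\mathbb Z^m$ with $\sum q_j=0$, set
$$\tau_q^\gamma=\exp\Big(\tfrac12\sum \mathcal L_{ir,js}\,p_{ir}p_{js}-\sum\gamma_{jr}\,p_{jr}\Big),\qquad p_{j0}=q_j.\tag{6.1}$$
We regard $p_{jr}$, $r\ge1$, as the power sums in the $j$th of $m$ sets of variables. Products of Schur functions form an orthonormal basis for the Hall inner product $(\ ,\ )$. This product is also the expectation of $f\bar g$ when the $p_{jr}$ are independent centered complex Gaussians of variance $r$ (see [17, I.4]).

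The next lemma is a form of the boson–fermion correspondence; compare [11], [22].

**Lemma 6.3.** *We have $\mathcal D=Z/(Z_1\cdots Z_m)$, where $Z=\sum_q(\tau_q^\gamma,\tau_q^{-\gamma})$ and $Z_j$ is the same quantity for the $j$th body alone.*

*Proof.* On the circle, $x\psi_j'(x)$ is a positive multiple of $\varphi_j/\varphi_j'$. So (5.1) says that the Laurent coefficients of $e^{-\gamma_j}\sqrt{\psi_j'}\,F\circ\psi_j$ satisfy $a_{-1-r}=\overline{a_r}$.

Let $e_{js}(z)$ be the coefficient of $y^s$ in $e^{\gamma_j(y)}\sqrt{\psi_j'(y)}/(z-\psi_j(y))$. It is a rational function vanishing at $\infty$, with one pole, of order $s+1$, at $\psi_j(0)$. On the $i$th disc,
$$e^{-\gamma_i(x)}\sqrt{\psi_i'(x)}\;e_{js}(\psi_i(x))=\delta_{ij}x^{-1-s}+\sum_{r\ge0}A_{ir,js}\,x^r,\tag{6.2}$$
where $A=A(\gamma)$ is given by
$$\sum_{r,s}A_{ir,js}\,x^ry^s=e^{\gamma_j(y)-\gamma_i(x)}\frac{\sqrt{\psi_i'(x)}\sqrt{\psi_j'(y)}}{\psi_i(x)-\psi_j(y)}-\frac{\delta_{ij}}{x-y}.$$
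The entries of $A$ decay exponentially, and $A(\gamma)^T=-A(-\gamma)$.

Let $J$ denote complex conjugation. In the basis $e_{js}$, the limiting operator $\mathcal S$ has off-diagonal blocks $(1-JA_{ii})^{-1}JA_{ij}$; the inverse exists by the uniqueness of $S_iI$. The two maps in the proof of Lemma 6.1 become Hilbert–Schmidt maps between $\ell^2$ and $L^2$, so $\mathcal D=\det_{\mathbb R}(1-\mathcal S)$. Thus $\mathcal D$ is the quotient of
$$\det\nolimits_{\mathbb R}(1-JA)=\det(1-\bar AA)=\det\big(1+A(-\gamma)^*A(\gamma)\big)=\sum_{R,R'}\det A(\gamma)_{R,R'}\,\overline{\det A(-\gamma)_{R,R'}}\tag{6.3}$$
by its one-body analogs. Here $R,R'$ run over finite index sets of equal size.

Such pairs are in bijection with the data $(q;\lambda^1,\dots,\lambda^m)$, where $\sum q_j=0$ and the $\lambda^j$ are partitions, by
$$\{r:(j,r)\in R\}\cup\{-1-s:(j,s)\notin R'\}=\{\lambda^j_l-l+q_j:l\ge1\}.$$
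It remains to show that $\det A(\gamma)_{R,R'}$ is the coefficient of $s_{\lambda^1}\cdots s_{\lambda^m}$ in $\tau_q^\gamma$, up to a sign independent of $\gamma$.

For large $N$, place $N+q_j$ points $x_\alpha$ in the $j$th disc, and let $z_\alpha=\psi(x_\alpha)$. Form the determinant of the $mN$ functions (6.2) with $s<N$ at these points. Divide it by $\prod x_\alpha^{-N}$ and by the Vandermonde determinant of the points in each disc. By the Cauchy–Binet formula the result is
$$\sum\pm\det A_{R,R'}\;s_{\lambda^1}\cdots s_{\lambda^m}.$$

On the other hand, the $e_{js}$ with $s<N$ span the functions $P(z)/\prod_j(z-\psi_j(0))^N$ with $\deg P<mN$. So before the division, the determinant is a constant independent of $q$ times
$$\prod_\alpha\frac{e^{-\gamma(x_\alpha)}\sqrt{\psi'(x_\alpha)}}{\prod_j(z_\alpha-\psi_j(0))^N}\ \prod_{\alpha<\beta}(z_\alpha-z_\beta).$$
After the division this expression becomes, up to sign and another such constant,
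$$\exp\Big(\tfrac12\iint \mathcal L\,d\mu\,d\mu-\int\gamma\,d\mu\Big)=\tau_q^\gamma,$$
where $\mu$ has mass $1$ at each $x_\alpha$ and mass $-N$ at the center of each disc. Taking $q=0$ and letting all $x_\alpha\to0$ shows that the overall constant is $\pm1$. None of the signs depends on $\gamma$. $\square$

*Proof of Theorem 2.2.* By (3.3) and Lemmas 6.1–6.3, it suffices to evaluate $Z/\prod Z_j$. Setting $p_{jr}=0$ for $r>N$ is an orthogonal projection. So we may compute $(\tau_q^\gamma,\tau_q^{-\gamma})$ as a limit of finite dimensional Gaussian integrals.

Put on $\partial X_j$ the image under $\psi_j(e^{it})$ of the real measure
$$\frac1{2\pi}\sum_{|r|\le N}p_{jr}e^{-irt}dt,\qquad p_{j,-r}=\overline{p_{jr}}.$$
Its mass is $q_j$. Let $\sigma$ be the sum of these measures, and let $v\in\mathcal H$ solve $-\Delta v=\sigma$. On the circle, $-\log|x-y|=\operatorname{Re}\sum_{r\ge1}(x\bar y)^r/r$. Therefore
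$$e^{-\sum|p_{jr}|^2/r}\,\tau_q^\gamma\,\overline{\tau_q^{-\gamma}}=\exp\Big(\iint\log|z-z'|\,d\sigma\,d\sigma-2\pi i\int U\,d\sigma\Big)=e^{-2\pi\|v\|^2-2\pi i\langle U,v\rangle},\tag{6.4}$$
where $U$ equals $u_j$ on $\partial X_j$ and is harmonic off these curves. This is a Coulomb gas with an integer total charge on each body.

Let $\mathcal H_j^\circ$ consist of the functions harmonic off $\partial X_j$, with projection $P_j^\circ$. Its orthogonal complement in $\mathcal H_j$ consists of functions supported in $X_j$, which are orthogonal to the other $\mathcal H_i$. So the spaces $\mathcal H_j^\circ$ also have Gram determinant $\det\mathcal G$. Their sum is closed, since $\mathcal G$ is invertible; let $P^\circ$ be the projection onto it.

In (6.4) we have $v=v_q^0+v_1+\dots+v_m$. Here $v_q^0$ comes from the modes $r=0$, and $v_j$ ranges over subspaces that exhaust $\mathcal H_j^\circ$ as $N\to\infty$. Use $v_1+\dots+v_m$ as the variable of integration, and divide by the one-body integrals. The Jacobian tends to $(\det\mathcal G)^{-1/2}$, and we obtain
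$$\frac{(\tau_q^\gamma,\tau_q^{-\gamma})}{Z_1\cdots Z_m}=(\det\mathcal G)^{-1/2}\,e^{-\frac\pi2\left(\|P^\circ U\|^2-\sum_j\|P_j^\circ U\|^2\right)}\,e^{-2\pi\|v_q\|^2-2\pi i\langle U,v_q\rangle},\tag{6.5}$$
with $v_q=(1-P^\circ)v_q^0$.

The functions $v_q$ and $(1-P^\circ)U$ are harmonic outside the bodies and constant on each of them. Let $w_k$ be the function of this kind with values $k_j$. The $w_k$ form a lattice of rank $m-1$ with Gram matrix $\operatorname{Cap}$. Since $\langle v_q,w_k\rangle=\sum q_jk_j$, the $v_q$ form the dual lattice. Poisson summation gives
$$\sum_qe^{-2\pi\|v_q\|^2-2\pi i\langle U,v_q\rangle}=\det\left(\tfrac12\operatorname{Cap}\right)^{1/2}\sum_ke^{-\frac\pi2\|(1-P^\circ)U+w_k\|^2}.$$

Combined with (6.5), the exponent of the $k$th term is $-\frac\pi2\big(\|U+w_k\|^2-\sum_j\|P_j^\circ U\|^2\big)$. The energies inside the bodies cancel, leaving $-\frac\pi2\mathcal E(k)$. This proves (2.4). $\square$

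## 7. Two parallel plates

Let $X_1$ lie in the closed lower half-plane and $X_2$ in the closed upper half-plane, each meeting the real axis exactly in $[0,L]$. The right side of (2.4) is invariant under rotations and dilations, so the direction of the plates is immaterial. Denote by $u_1(x)$ and $u_2(x)$ the boundary values from above and from below, respectively; they exist almost everywhere. Translate $(X_2,u_2)$ by $id$, and let $\mathcal D(d)$ be the value of (2.4).

**Theorem 7.1.** *We have*
$$\lim_{d\to0}\,d\log\mathcal D(d)=\frac{\pi L}{24}-\frac\pi2\min_{k\in\mathbb Z}\int_0^L\big(u_1(x)-u_2(x)+k\big)^2dx.\tag{7.1}$$

**Remark 3.** The first term is the Casimir amplitude of [1], [3] for central charge one. The plates attract if their mean square mismatch is less than $\frac1{12}$, and repel if it is greater.

*Proof.* *The energy.* Take both contours in (2.3) to be the midline $\operatorname{Im}z=d/2$. With $U=u_1+k-u_2$ we get
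$$\mathcal E(k)=\int(h_k\,\partial_yU-U\,\partial_yh_k)\,dx .$$
These harmonic functions are bounded. So $d$ times the integrand is bounded, is $O(x^{-2})$ at infinity, and tends to $0$ for $x\notin[0,L]$.

For almost every $x\in(0,L)$, after magnification by $1/d$ about $x$, the functions $u_1$ and $u_2$ tend to constants in the strip between the plates. Since $h_k-u_j-k_j$ vanishes on the $j$th plate, $h_k$ tends to the linear interpolation of its two boundary values. Hence
$$d\,\mathcal E(k)\to\int_0^L\big(u_1(x)-u_2(x)+k\big)^2dx .$$
Both sides are quadratic polynomials in $k$. It follows that $d\operatorname{Cap}\to L$, and that the theta series contributes the second term of (7.1).

It remains to prove that
$$-\log\det\mathcal G=\sum_{r\ge1}\frac1r\operatorname{tr}(P_1P_2)^r\sim\frac{\pi L}{12d}.\tag{7.2}$$

*Lower bound.* Let $\Pi$ project onto the functions harmonic off the midline, and put $Q_j=\Pi P_j\Pi$. Functions supported above this line are orthogonal to $\mathcal H_1$, and those supported below it are orthogonal to $\mathcal H_2$. So $P_1P_2=P_1\Pi P_2$, and $\operatorname{tr}(P_1P_2)^r=\operatorname{tr}(Q_1Q_2)^r$.

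On functions on the line, $Q_j$ is the Markov operator that runs Brownian motion until it hits $X_j$, and then until it returns to the line. Its kernel is smooth on $\mathbb R\cup\{\infty\}$. Since we work modulo constants, the trace of a product of such operators is the integral of its kernel over the diagonal, minus $1$.

Near a point of $(0,L)$, the kernel of $Q_j$ is asymptotically the Cauchy density of scale $d$. Fatou's lemma gives $\liminf d\operatorname{tr}(Q_1Q_2)^r\ge L/(2\pi r)$. All terms of (7.2) are nonnegative and $\sum_r1/(2\pi r^2)=\pi/12$, so the lower bound follows.

*Upper bound.* Let $Q^{(s)}$ be the compression of $P_2$ to the functions harmonic off the horizontal line at distance $s$ below $X_2$. Then
$$Q^{(s)}=E_sQ^{(0)}E_s,\qquad0\le Q^{(0)}\le1,$$
where $E_s$ is the Poisson semigroup. Enlarging $X_1$ to the lower half-plane increases $P_1$, and turns the nonzero eigenvalues of $P_2P_1P_2$ into those of $Q^{(d)}$. The inequality $\operatorname{tr}(EQE)^r\le\operatorname{tr}(E^rQ^rE^r)$ for positive operators [16] now gives
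$$\operatorname{tr}(P_1P_2)^r\le\operatorname{tr}\big(Q^{(d)}\big)^r\le\operatorname{tr}Q^{(rd)}.$$

The diagonal of the kernel of $Q^{(s)}$ is an average of Poisson kernels from points of $X_2$. As $s\to0$, its product with $s$ is bounded and is $O(x^{-2})$ at infinity. This product tends to $\frac1{2\pi}$ on $(0,L)$ and to $0$ off $[0,L]$. Hence $s\operatorname{tr}Q^{(s)}\to L/(2\pi)$.

For $s\ge1$ the diagonal is $(1+O(1/s))\,s/(\pi(x^2+s^2))$. So $\operatorname{tr}Q^{(s)}\le C/s$ for all $s>0$. Dominated convergence in $r$ completes the proof of (7.2). $\square$

## 8. Two parallel fluctuating slits

Let $w_x=w_0+x(1+i)$, $x\in\mathbb Z$, be a diagonal of white vertices. The *fluctuating slit* $[\circ\times]_a$ of [10] has monomers at $w_1,w_3,\dots,w_{2a-1}$ and separations at $w_2,w_4,\dots,w_{2a}$. It is the gap formed by the faces around the monomers and the face between $w_{2a}$ and $w_{2a+1}$. In $[\times\circ]_a$ the monomers and separations are interchanged.

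Translate $[\times\circ]_a$ by $(t+1)(-1+i)$, so that it faces $[\circ\times]_a$ across $t$ white diagonals. Let $\omega_\parallel(a,t)$ be the correlation of the two slits.

**Theorem 8.1.** *Let $a\sim\alpha n$ and $t\sim2\delta n$, with $\alpha,\delta>0$ and $t$ of fixed parity. Then*
$$\frac{\omega_\parallel(a,t)}{\omega([\circ\times]_a)\,\omega([\times\circ]_a)}$$
*converges to a positive limit $\mathcal D_{\rm even}(\alpha/\delta)$ or $\mathcal D_{\rm odd}(\alpha/\delta)$, given by (2.4) and Lemma 8.2 below. As $\alpha/\delta\to\infty$,*
$$\log\mathcal D_{\rm even}\sim-\frac\pi{12}\,\frac\alpha\delta,\qquad\log\mathcal D_{\rm odd}\sim\frac\pi{24}\,\frac\alpha\delta.\tag{8.1}$$

**Remark 4.** Conjecture 5.2 of [10] asserts that $\mathcal D_{\rm even}=\sqrt{1+\alpha^2/\delta^2}$, and is therefore false. Moving one slit by a single diagonal turns repulsion into attraction.

**Lemma 8.2.** *Fluctuating slits are flat. Suppose they have a fixed orientation, scale to a segment $X$, and have their separations in $W_0$. Then they converge to $(X,u)$, where $u$ is constant on each side of $X$, equal modulo $1$ to $\frac18$ on the northwest side and to $\frac58$ on the southeast side. If the separations are in $W_1$, the two values are interchanged. In both cases $u$ is given by (8.3).*

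*Proof.* At a separation $w$, a holomorphic function satisfies both $KF(w)=0$ and $\Lambda_wF=0$, where
$$\Lambda_wF=F(w-1)-iF(w+i).$$
Let $c=1-i$ if the separations are in $W_0$, and $c=1+i$ if they are in $W_1$. Then the constant $c$ is holomorphic on the slit graph. So is a white function that is constant on the sublattice of the separations and zero on the other one.

By [10, Corollary 2.6] the slit has $\omega>0$, so the rows and the columns of $K_O$ are independent. If a finite set had no more neighbors than elements, every holomorphic function would vanish on these neighbors. The two solutions above exclude this, so the slit is proper. Along each side, the black vertices have degree $3$, and the white ones have degrees $2$ and $4$ alternately. So the slits are flat.

Take a subsequence as in Proposition 5.1. Since $\omega>0$, a holomorphic function that decays at infinity vanishes, and hence $F_n^c=c$. With $\eta'=\eta\bar c/c$, formula (5.3) gives
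$$E=\frac\varphi{\varphi+\eta'},\qquad F^{ic}=ic\,\frac{\varphi-\eta'}{\varphi+\eta'}.\tag{8.2}$$

It remains to find $\eta'$. In Fourier variables $\xi_1,\xi_2$, with $s=\xi_1+\xi_2$, the symbols of $\Lambda$ and $K$ are
$$\hat\Lambda=e^{-i\xi_1}(1-ie^{is}),\qquad\hat K=e^{i\xi_1}(1-ie^{-is})-\hat\Lambda .$$
At fixed $s$, the mean of $\hat\Lambda/\hat K$ over $\xi_1$ is $-1$ for $0<s<\pi$ and $0$ for $-\pi<s<0$. Therefore
$$\Lambda_{w_x}K^{-1}(\cdot,w_y)=\frac1{\pi i(x-y)}\qquad\text{for odd }x-y .$$

Now $F_n^{ic}-ic$ is a combination of the functions $K^{-1}(\cdot,w_y)$ at the monomers. So, on the parity class of the separations, $\Lambda_{w_x}F_n^{ic}$ is a rational function of $x$. It has at most simple poles at the monomers, vanishes at the separations, and tends to $\Lambda(ic)\ne0$ at infinity. For $[\circ\times]_a$ it must equal
$$\Lambda(ic)\prod_{j=1}^a\frac{x-2j}{x-2j+1},$$
and for $[\times\circ]_a$ the product is inverted.

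Let $z_\circ$ and $z_\times$ be the monomer end and the separation end of $X$. Outside $X$ the product converges to
$$R(z)=\sqrt{\frac{z-z_\times}{z-z_\circ}}=\frac{\varphi(z)-\varphi(z_\times)}{\varphi(z)+\varphi(z_\times)}.$$
So $F^{ic}$ is unbounded at $z_\circ$, and (8.2) forces $\eta'=-\varphi(z_\circ)=\varphi(z_\times)$. Since $1/\varphi'$ is a positive multiple of $1-\eta'^2/\varphi^2$, formula (5.3) gives
$$e^{2\pi iu}=\frac c{\bar c}\,\varphi(z_\times)\,\frac R{|R|}.\tag{8.3}$$

This does not depend on the subsequence. Finally, $\varphi(z_\times)=\pm e^{i\pi/4}$, and $R/|R|$ equals $\pm i$ on the northwest side and $\mp i$ on the southeast side. The stated values follow. $\square$

*Proof of Theorem 8.1.* Convergence follows from Theorem 2.2 and Lemma 8.2. The limiting segments have $L/d=\alpha/\delta$. The separations of the two slits lie in the same sublattice exactly when $t$ is even. By Lemma 8.2, the values of $u$ on the facing sides then differ by $\frac12$ modulo $1$; for odd $t$ they differ by an integer. Theorem 7.1 gives (8.1), as $\frac\pi{24}-\frac\pi8=-\frac\pi{12}$. $\square$

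## 9. Concluding remarks

We have seen that a large flat gap acts on other gaps only through its shape and one harmonic function, and that the resulting force is a Casimir force. For fluctuating slits we found this function explicitly. It would be useful to have a rule that produces its boundary values from an arbitrary periodic boundary pattern.

Our results do not cover charged gaps. Formula (6.4) suggests that Coulomb's law and the Casimir law are parts of one statement about macroscopic gaps of arbitrary charge. Nor do they cover boundaries along which the height grows linearly, such as the bars of charge of [10, §9], because these change the slope of the surrounding dimer system.
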